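\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\usepackage[utf8]{inputenc}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}[definition]{Example}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{remark}[definition]{Remark}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\diag}{{\rm diag}}

\title{Linearized Reed-Solomon lattices and counterexamples to the Cassels--Swinnerton-Dyer conjecture over any global function field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The conjecture of Cassels and Swinnerton-Dyer says that a product of $n \geq 3$ independent linear forms that stays away from zero on the non-zero integer vectors is a multiple of a rational form. In Margulis' formulation, every bounded orbit of the diagonal group in the space of lattices is closed. Over the Laurent series field $\F_q((1/t))$, a counterexample has been found for $n=4$ in characteristic $3$. In this work, we show that the conjecture fails over $\F_q((1/t))$ for every $n \geq 3$ and every prime power $q$. Our linear forms are codewords of a linearized Reed-Solomon code, with messages restricted to a closed subfield. We also show that the bounded orbits that are not closed fill a set of Hausdorff dimension at least $2(n-1)$, that norm forms need not be isolated, and that a single compact set contains infinitely many compact orbits. The counterexamples extend to every global function field, and for $n=3$ they are given by one formula for all $q$.
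\end{abstract}

\section{Introduction} \label{sec intro}

Products of linear forms are among the oldest objects in the geometry of numbers. The \textit{norm form} of a totally real number field of degree $n$ is a product of $n$ real linear forms, and it stays away from zero on the non-zero integer vectors. Cassels and Swinnerton-Dyer \cite{csd} asked whether, up to scalars, there are any other such products when $n=3$. They showed that a negative answer implies Littlewood's conjecture, and that cubic norm forms are \textit{isolated} among such products. Margulis \cite{margulis} stated the conjecture for all $n \geq 3$ in dynamical terms: A bounded orbit of the diagonal group in $\SL_n(\mathbb{R})/\SL_n(\mathbb{Z})$ is closed. It is also expected that a compact set contains only finitely many closed orbits \cite{margulis, elmv}. Einsiedler, Katok and Lindenstrauss \cite{ekl} proved that the union of the bounded orbits has Hausdorff dimension $n-1$, the dimension of a single orbit.

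The same questions make sense with $\mathbb{Z}$ and $\mathbb{R}$ replaced by $\F_q[t]$ and $\F_q((1/t))$. When the field of constants is infinite, Littlewood's conjecture is false \cite{davenport-lewis}, but finite fields of constants have proven much harder. Einsiedler, Lindenstrauss and Mohammadi \cite{elm} classified the invariant measures of positive entropy in this setting. Adiceam, Nesharim and Lunnon \cite{anl} disproved the $t$-adic Littlewood conjecture in characteristic $3$ by means of an automatic sequence, and this has been extended to all odd characteristics \cite{lai-sprang}. The closest result to ours is due to Huang and Shi \cite{huang-shi}, who obtained a bounded orbit that is not closed for $n=4$ in characteristic $3$. To the best of our knowledge, no counterexample has been given in the original case $n=3$, for any $q$, and no family of counterexamples with dimension larger than $n-1$ has been given for any $n \geq 3$.

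In this work, we disprove the conjecture over $\F_q((1/t))$ for all $n \geq 3$ and all $q$. Here is the smallest instance. Let $\theta_0 \in \F_2((1/t))$ be the root of negative degree of
$$ X^3 + t^3 X^2 + (t^3+1) X + 1, $$
let $\theta_1 = 1/(\theta_0+1)$ and $\theta_2 = 1/(\theta_1+1)$ be the other roots, and put $\ell_i = x + \theta_i y + \theta_i^2 z$. Then
$$ \left| (\ell_0 + \lambda t \ell_1) \, \ell_1 \, \ell_2 \right| \geq 1 $$
for all non-zero $(x,y,z) \in \F_2[t]^3$ and for \textit{every} series $\lambda \in \F_2((1/t^3))$.

Our construction can be phrased in terms of the \textit{linearized Reed-Solomon codes} of Mart\'inez-Pe\~nas \cite{linearized}. These codes rest on the fact that evaluation of a skew polynomial on a conjugacy class can be replaced by an operator that is linear over the centralizer \cite{lam-leroy, leroy}. We use the class of $t$ in a cyclic extension of $\F_q(t)$. Linearity over the centralizer turns codewords into linear forms in polynomial variables. The extension is chosen so that skew polynomials of low degree with coefficients in a certain subfield have no roots in the class. This produces a determinant that is a non-zero polynomial, and that determinant bounds the product of the forms from below.

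Several ingredients are known from elsewhere. The determinant is the reduced norm of a cyclic division algebra, and its non-vanishing is the principle behind algebraic space-time codes \cite{sethuraman, belfiore}. It is pointed out in \cite{elm} that closed subfields of $\F_q((1/t))$ give invariant sets with no real analogue, because the diagonal group over such a subfield is cocompact. In the rank-one case $n=2$, families of badly approximable elements defined by anisotropic equations appear in \cite{baum-sweet, hines}. Our contribution is to combine a closed subfield with a division algebra of arbitrary degree, and to draw the consequences in higher rank.

Our method does not apply to the real conjecture, since $\mathbb{R}$ has no proper closed subfields. It also does not decide Littlewood's conjecture over $\F_q((1/t))$.

The paper is organized as follows. In Section \ref{sec forms}, we collect the standard facts relating products of linear forms with diagonal orbits. In Section \ref{sec lattices}, we recall linearized Reed-Solomon codes, define the associated lattices (Definition \ref{def lattices}) and bound their products from below (Theorem \ref{th product}). From this bound we obtain the counterexamples (Theorem \ref{th counterexample}), their Hausdorff dimension (Theorem \ref{th dimension}) and the infinitude of compact orbits in a compact set (Theorem \ref{th compact orbits}). Section \ref{sec explicit} contains explicit instances and the extension to all global function fields. The auxiliary cyclic extension is constructed in Appendix \ref{app extension}.

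\section{Products of linear forms and diagonal orbits} \label{sec forms}

In this section, we fix notation and recall the two languages in which the conjecture is stated. None of the material here is new.

\subsection{Admissible matrices} \label{subsec admissible}

Fix a power $q$ of a prime $p$ and an integer $n \geq 2$. We write
$$ K = \F_q(t) \quad \textrm{and} \quad K_\infty = \F_q((1/t)), $$
with the absolute value $|f| = q^{\deg(f)}$. Rows and columns of $n \times n$ matrices are indexed by $0,1,\ldots,n-1$. We regard the rows $B_0, B_1, \ldots, B_{n-1}$ of a matrix $B$ as linear forms on column vectors.

\begin{definition}[\textbf{Admissible and algebraic matrices}] \label{def admissible}
For $B \in \GL_n(K_\infty)$, we define its normalized minimum as
$$ \mu(B) = \frac{1}{|\det(B)|} \inf \left\{ \prod_{i=0}^{n-1} |B_i(\mathbf{x})| \;\middle|\; \mathbf{x} \in \F_q[t]^n, \ \mathbf{x} \neq \mathbf{0} \right\}. $$
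We say that $B$ is admissible if $\mu(B) > 0$. We say that $B$ is algebraic if each of its rows is proportional to a vector whose entries are algebraic over $K$.
\end{definition}

Both notions are unaffected by scaling the rows. If the product $B_0 B_1 \cdots B_{n-1}$ is proportional to a form with coefficients in $K$, then its linear factors are defined over the algebraic closure of $K$ up to scalars, and thus $B$ is algebraic. The analogue of the Cassels--Swinnerton-Dyer conjecture therefore predicts that, for $n \geq 3$, every admissible matrix is algebraic.

\subsection{Bounded and compact orbits} \label{subsec orbits}

Let $X_n = \SL_n(K_\infty)/\SL_n(\F_q[t])$, and let $A$ be the diagonal subgroup of $\SL_n(K_\infty)$. We identify the class of $h \in \SL_n(K_\infty)$ with the lattice $h \F_q[t]^n$. A subset of $X_n$ is \textit{bounded} if it has compact closure. By Mahler's criterion \cite{mahler}, this happens if, and only if, the non-zero vectors of its lattices are bounded away from $\mathbf{0}$.

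\begin{definition}[\textbf{Lattices of matrices}]
For $B \in \GL_n(K_\infty)$, we denote by $[B] \in X_n$ the class of $\diag(\det(B)^{-1},1,\ldots,1) B$. For $c > 0$, we define
$$ \Omega_c = \{ [B] \mid B \in \GL_n(K_\infty), \ \mu(B) \geq c \} \subseteq X_n. $$
\end{definition}

The map $B \mapsto [B]$ is continuous, and scaling the rows of $B$ does not change the orbit $A[B]$. We will use the following well-known properties, whose short proofs we include.

\begin{lemma} \label{lemma orbits}
The following hold:
\begin{enumerate}
\item
For every $c>0$, the set $\Omega_c$ is compact and $A$-invariant.
\item
If $A[B]$ is compact, then $B$ is algebraic. There are only countably many compact orbits.
\item
Let $\F \subseteq K_\infty$ be a cyclic extension of $K$ of degree $n$, with Galois group $\langle \sigma \rangle$ and basis $\gamma_0, \gamma_1, \ldots, \gamma_{n-1}$. If $B = (\sigma^i(\gamma_j))_{i,j}$, then $A[B]$ is compact.
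\end{enumerate}
\end{lemma}
\begin{proof}
We treat the items in order:
\begin{enumerate}
\item
A lattice lies in $\Omega_c$ if, and only if, each of its non-zero vectors $\mathbf{v}$ satisfies $\prod_i |v_i| \geq c$. This condition is closed and $A$-invariant. It implies $\max_i |v_i| \geq c^{1/n}$, so Mahler's criterion applies.
\item
The stabilizer of $[B]$ is cocompact in $A$. Hence its image by $a \mapsto (\deg(a_{ii}))_i$ has finite index in the group of integer vectors with sum zero. In particular, the stabilizer contains an element $a$ with pairwise distinct diagonal entries. Then $aB = B\gamma$ for some $\gamma \in \SL_n(\F_q[t])$, so the rows of $B$ are left eigenvectors of $\gamma$ for $n$ distinct eigenvalues. Thus $B$ is algebraic. Moreover, $\gamma$ determines the rows of $B$ up to order and scalars, and there are countably many $\gamma$.
\item
The elements of $\F$ that multiply $\bigoplus_j \F_q[t] \gamma_j$ into itself form an order. The infinite place of $K$ splits into $n$ places of $\F$. By Dirichlet's unit theorem \cite[Chapter 14]{rosen}, as $\varepsilon$ runs over the units of norm $1$ of this order, the vectors $(\deg(\sigma^i(\varepsilon)))_i$ form a group of rank $n-1$. Hence the matrices $\diag(\sigma^i(\varepsilon))_i$ form a cocompact subgroup of $A$, and they stabilize $[B]$. \qedhere
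\end{enumerate}
\end{proof}

Since a bounded closed orbit is compact, we deduce the following:

\begin{corollary} \label{cor not closed}
If $B \in \GL_n(K_\infty)$ is admissible and not algebraic, then $A[B]$ is bounded and not closed.
\end{corollary}

\section{Linearized Reed-Solomon lattices} \label{sec lattices}

In this section, we build admissible matrices from linearized Reed-Solomon codes. We first recall the codes, then choose the field and the conjugacy class, and finally prove the main results.

\subsection{Operator polynomials and linearized Reed-Solomon codes} \label{subsec codes}

We only need commutative fields, zero derivations and one conjugacy class. Let $\F$ be a field with an automorphism $\sigma$. The skew polynomial ring $\F[x;\sigma]$ is defined by the rule $xb = \sigma(b)x$, for $b \in \F$ \cite{ore}. The evaluation $F(b)$ of a skew polynomial $F$ is the remainder of its right division by $x-b$.

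\begin{definition}[\textbf{Operators, classes and centralizers \cite{lam-leroy, leroy}}]
For $a \in \F^*$, let $\D_a : \F \longrightarrow \F$ be given by $\D_a(b) = \sigma(b)a$. The conjugacy class of $a$ is $C(a) = \{ \D_a(b)b^{-1} \mid b \in \F^* \}$, and its centralizer is $\{ b \in \F \mid \D_a(b) = ab \}$, which is the fixed field $\F^\sigma$. For $F = \sum_i F_i x^i \in \F[x;\sigma]$, we write
$$ F^{\D_a}(b) = \sum_i F_i \D_a^i(b). $$
\end{definition}

The next lemma is the linearization on which \cite{linearized} is based.

\begin{lemma}[\textbf{\cite{leroy, linearized}}] \label{lemma linearization}
The map $F^{\D_a} : \F \longrightarrow \F$ is linear over $\F^\sigma$, and $F(\D_a(b)b^{-1}) = F^{\D_a}(b)b^{-1}$, for all $b \in \F^*$.
\end{lemma}

\begin{definition}[\textbf{Linearized Reed-Solomon codes \cite{linearized}}]
Let $\beta_0, \beta_1, \ldots, \beta_{n-1} \in \F$ be linearly independent over $\F^\sigma$, and let $1 \leq k \leq n$. The corresponding linearized Reed-Solomon code consists of the vectors $(F^{\D_a}(\beta_j))_j \in \F^n$ with $\deg(F) < k$. We call $F$ the message of the codeword.
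\end{definition}

The rank weight of a vector is the dimension over $\F^\sigma$ of the span of its entries. The following is the case of one conjugacy class of \cite[Theorem 4]{linearized}:

\begin{lemma}[\textbf{\cite{linearized}}] \label{lemma msrd}
A non-zero message of degree less than $k$ gives a codeword of rank weight at least $n-k+1$. In particular, the generator matrix $(\D_a^i(\beta_j))_{i,j}$ for $k=n$ is invertible.
\end{lemma}

\subsection{A conjugacy class with no roots over a subfield} \label{subsec class}

For $k=n$, the code is the whole space and its minimum rank weight is $1$. In this subsection, we arrange that the minimum rank weight becomes $n$ when the messages are restricted to a subfield. Put
$$ w = t^n, \quad E = \F_q(w) \subseteq K \quad \textrm{and} \quad E_\infty = \F_q((1/w)) \subseteq K_\infty. $$
The elements $1, t, \ldots, t^{n-1}$ form a basis of $K$ over $E$, and of $K_\infty$ over $E_\infty$. Since the degree of a non-zero element of $E_\infty$ is a multiple of $n$, we have
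\begin{equation} \label{eq orthogonal}
\left| \sum_{j=0}^{n-1} c_j t^j \right| = \max_j |c_j t^j|, \quad \textrm{for all } c_0, c_1, \ldots, c_{n-1} \in E_\infty.
\end{equation}

The following lemma is proven in Appendix \ref{app extension}. Explicit choices are given in Section \ref{sec explicit}.

\begin{lemma} \label{lemma extension}
For every $q$ and $n$, there exists a cyclic extension $L$ of $E$ of degree $n$ such that $L \subseteq E_\infty$ and the prime $w$ of $\F_q[w]$ is inert in $L$.
\end{lemma}

Fix such a field $L$ and a generator $\sigma$ of its Galois group. Let $\mathcal{O}_L$ be the integral closure of $\F_q[w]$ in $L$. From now on, we take
$$ \F = L(t) = L \oplus Lt \oplus \cdots \oplus Lt^{n-1} \subseteq K_\infty. $$
Since $\sigma$ fixes $t^n = w$, it extends to an automorphism of $\F$ by $\sigma(t) = t$. This extension has order $n$ and fixed field $K$. We work with the conjugacy class of $t$ and write $\D = \D_t$. Thus
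$$ \D^i(\xi) = \sigma^i(\xi) t^i \quad \textrm{and} \quad \D^n(\xi) = w \xi, $$
for all $\xi \in \F$ and $i \geq 0$.

\begin{proposition} \label{prop no roots}
Let $F \in L[x;\sigma]$ be non-zero with $\deg(F) < n$. Then $F$ has no roots in $C(t)$. Equivalently, $F^\D(\xi) \neq 0$ for all $\xi \in \F^*$.
\end{proposition}
\begin{proof}
The two statements are equivalent by Lemma \ref{lemma linearization}. As $w$ is inert, there is a unique valuation $\nu$ of $L$ above $w$ with $\nu(w) = n$. It satisfies $\nu(L^*) = n\mathbb{Z}$ and $\nu \circ \sigma = \nu$. Extend it to $\F$ by
$$ \nu \left( \sum_{j=0}^{n-1} f_j t^j \right) = \min_j \left( \nu(f_j) + j \right), $$
for $f_j \in L$. This function satisfies the ultrametric inequality. Directly from the definition, $\nu(f\xi) = \nu(f) + \nu(\xi)$ and $\nu(\D(\xi)) = \nu(\xi) + 1$, for $f \in L^*$ and $\xi \in \F^*$. Hence, if $F_i \neq 0$, then
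$$ \nu(F_i \D^i(\xi)) \equiv \nu(\xi) + i \pmod{n}. $$
The non-zero terms of $F^\D(\xi) = \sum_{i=0}^{n-1} F_i \D^i(\xi)$ therefore have pairwise distinct values of $\nu$, and their sum is not zero.
\end{proof}

We now express this proposition as the non-vanishing of a determinant.

\begin{definition}[\textbf{Coordinate matrices}]
For $\xi \in \F$, we define $R(\xi) = (r_{ij})_{i,j} \in L^{n \times n}$ by
$$ \D^i(\xi) = \sum_{j=0}^{n-1} r_{ij} t^j, $$
for $i = 0,1,\ldots,n-1$.
\end{definition}

\begin{proposition} \label{prop determinant}
If $\xi \in \mathcal{O}_L[t]$ is non-zero, then $\det(R(\xi))$ is a non-zero element of $\F_q[w]$. In particular, $|\det(R(\xi))| \geq 1$.
\end{proposition}
\begin{proof}
Write $R = R(\xi)$. A non-trivial linear relation over $L$ among the rows of $R$ is a non-zero $F \in L[x;\sigma]$ with $\deg(F) < n$ and $F^\D(\xi) = 0$. Hence $\det(R) \neq 0$ by Proposition \ref{prop no roots}. The set $\mathcal{O}_L[t] = \bigoplus_{j=0}^{n-1} \mathcal{O}_L t^j$ is stable by $\D$, so the entries of $R$ and its determinant lie in $\mathcal{O}_L$.

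It remains to see that $\sigma$ fixes $\det(R)$. Define
$$ S = \left( \begin{array}{cc} 0 & I_{n-1} \\ w & 0 \end{array} \right) \in \GL_n(E), $$
and compute the coordinates of $\D(\xi), \D^2(\xi), \ldots, \D^n(\xi)$ in two ways. Since $\D^n(\xi) = w\xi$, they are the rows of $SR$. Since $\D^{i+1}(\xi) = \sum_j \sigma(r_{ij}) t^{j+1}$ and $t^n = w$, they are also the rows of $\sigma(R)S$. Thus $\sigma(R)S = SR$, which gives $\sigma(\det(R)) = \det(R)$. We conclude that $\det(R) \in \mathcal{O}_L \cap E = \F_q[w]$.
\end{proof}

\begin{remark}
Propositions \ref{prop no roots} and \ref{prop determinant} are classical in the language of cyclic algebras: The ring $L[x;\sigma]/(x^n - w)$ is a division algebra, and $\det(R(\xi))$ is a reduced norm. What matters for us is that this algebra is split both by the global field $K$ and by the local field $E_\infty$.
\end{remark}

\subsection{The lattices and their minima} \label{subsec minima}

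Fix a basis $\beta_0, \beta_1, \ldots, \beta_{n-1} \in \mathcal{O}_L$ of $L$ over $E$. It is also a basis of $\F$ over $K$. Let
$$ M = (\D^i(\beta_j))_{i,j} \quad \textrm{and} \quad \Delta = \det \left( (\sigma^i(\beta_j))_{i,j} \right). $$
Thus $M$ is the generator matrix of a linearized Reed-Solomon code with $k=n$. It is invertible by Lemma \ref{lemma msrd}, and
\begin{equation} \label{eq det M}
|\det(M)| = q^{n(n-1)/2} |\Delta|.
\end{equation}

\begin{definition}[\textbf{Linearized Reed-Solomon lattices}] \label{def lattices}
For $g \in \GL_n(E_\infty)$, we call $[gM] \in X_n$ the linearized Reed-Solomon lattice with message matrix $g$.
\end{definition}

The rows of $gM$ are the codewords whose messages are the rows of $g$, after extending scalars from $\F$ to $K_\infty$. For $g = I$, the product of the rows is a multiple of a norm form of $\F$ over $K$. Our first main result says that the usual lower bound for this norm form survives for every message matrix over $E_\infty$.

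\begin{theorem} \label{th product}
For every $g \in \GL_n(E_\infty)$ and every non-zero $\mathbf{x} \in \F_q[t]^n$, it holds that
$$ \prod_{i=0}^{n-1} |(gM)_i(\mathbf{x})| \geq q^{n(n-1)/2} |\det(g)|. $$
That is, $\mu(gM) \geq |\Delta|^{-1}$, and all linearized Reed-Solomon lattices lie in the compact set $\Omega_{1/|\Delta|}$.
\end{theorem}
\begin{proof}
Let $\xi = \sum_j \beta_j x_j$, which is a non-zero element of $\mathcal{O}_L[t]$. Since $\D$ is linear over $K$, we have $M_i(\mathbf{x}) = \D^i(\xi)$. In other words,
$$ M\mathbf{x} = R(\xi) \, (1, t, \ldots, t^{n-1})^T. $$
Let $Y = g R(\xi)$. Its entries $y_{ij}$ lie in $E_\infty$, because $L \subseteq E_\infty$. By (\ref{eq orthogonal}),
$$ |(gM)_i(\mathbf{x})| = \left| \sum_{j=0}^{n-1} y_{ij} t^j \right| = \max_j |y_{ij} t^j|. $$
Expanding the determinant of the matrix $(y_{ij}t^j)_{i,j}$ and using the ultrametric inequality, we obtain
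$$ \prod_{i=0}^{n-1} \max_j |y_{ij} t^j| \geq \left| \det \left( (y_{ij}t^j)_{i,j} \right) \right| = q^{n(n-1)/2} |\det(g)| \, |\det(R(\xi))|. $$
The first claim now follows from Proposition \ref{prop determinant}, and the second from (\ref{eq det M}).
\end{proof}

\subsection{Bounded orbits that are not closed} \label{subsec counterexamples}

In this subsection, we deduce the remaining main results from Theorem \ref{th product}. They hold for all $n \geq 2$, but their interest lies in the case $n \geq 3$.

For $\lambda \in E_\infty$, let $M(\lambda)$ be the matrix obtained from $M$ by replacing the row $M_0$ with $M_0 + \lambda M_1$.

\begin{theorem} \label{th counterexample}
Let $\lambda \in E_\infty$ be transcendental over $K$. Then $M(\lambda)$ is admissible and not algebraic. In particular, the product of its rows is not proportional to a form with coefficients in $K$, and the orbit $A[M(\lambda)]$ is bounded and not closed. Hence the Cassels--Swinnerton-Dyer conjecture fails over $\F_q((1/t))$, for every $n \geq 3$ and every $q$.
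\end{theorem}
\begin{proof}
We have $M(\lambda) = gM$ for an elementary matrix $g \in \GL_n(E_\infty)$, so $M(\lambda)$ is admissible by Theorem \ref{th product}.

Assume that $\rho (M_0 + \lambda M_1)$ has algebraic entries, for some $\rho \in K_\infty^*$. The vectors $M_0$ and $M_1$ are linearly independent and have algebraic entries. Solving a $2 \times 2$ linear system shows that $\rho$ and $\rho\lambda$ are algebraic. Then so is $\lambda$, which is a contradiction. Thus $M(\lambda)$ is not algebraic, and Corollary \ref{cor not closed} gives the claim on its orbit.

Finally, such elements $\lambda$ exist because $E_\infty$ is uncountable.
\end{proof}

One may take, for instance, the Liouville series $\lambda = \sum_{j \geq 1} w^{-j!}$. Since there are arbitrarily small transcendental $\lambda$, the isolation theorem of \cite{csd} has no analogue for our norm form:

\begin{corollary}
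The orbit $A[M]$ is compact, and every neighbourhood of $[M]$ contains points of $\Omega_{1/|\Delta|}$ whose orbits are not closed.
\end{corollary}
\begin{proof}
The first claim is Item 3 in Lemma \ref{lemma orbits}, after scaling the rows of $M$. For the second, let $\lambda \to 0$ in Theorem \ref{th counterexample} and use Theorem \ref{th product}.
\end{proof}

We next measure the set of counterexamples. We give $X_n$ any metric that is locally bi-Lipschitz to the maximum norm on matrices. Then $K_\infty$ has Hausdorff dimension $1$, and each $A$-orbit has dimension $n-1$. The next result should be compared with the value $n-1$ in the real case \cite{ekl}.

\begin{theorem} \label{th dimension}
The set of points of $\Omega_{1/|\Delta|}$ whose $A$-orbit is not closed has Hausdorff dimension at least $2(n-1)$.
\end{theorem}
\begin{proof}
Let $\mathfrak{m} = \{ y \in K_\infty \mid |y| < 1 \}$ and $\mathfrak{m}_0 = \mathfrak{m} \cap E_\infty$, and consider
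$$ \mathcal{Y} = (1 + \mathfrak{m})^{n-1} \times \mathfrak{m}_0^{n^2-n} $$
with the maximum metric. For the Haar measures, a ball of radius $r < 1$ has measure comparable to $r$ in $1+\mathfrak{m}$, and comparable to $r^{1/n}$ in $\mathfrak{m}_0$. Hence a ball of radius $r$ in $\mathcal{Y}$ has measure comparable to
$$ r^{n-1} \cdot r^{(n^2-n)/n} = r^{2(n-1)}. $$
By the mass distribution principle, $\mathcal{Y}$ has Hausdorff dimension at least $2(n-1)$.

Write a point of $\mathcal{Y}$ as $y = (a_1, \ldots, a_{n-1}, (g_{ij})_{i \neq j})$. Let $g$ be the matrix with these off-diagonal entries and with ones on the diagonal. Then $g \in \GL_n(E_\infty)$ and $\det(g) \in 1 + \mathfrak{m}$. Choose $a_0 \in 1+\mathfrak{m}$ so that
$$ Z(y) = \diag(a_0, a_1, \ldots, a_{n-1}) \, g $$
has determinant $1$. We recover $y$ from $Z = Z(y)$ by $a_i = Z_{ii}$ and $g_{ij} = Z_{ij}/Z_{ii}$. This map is Lipschitz, since $|Z_{ii}| = 1$ and $|Z_{ij}| \leq 1$. Hence $Z(\mathcal{Y})$ has dimension at least $2(n-1)$.

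On $\SL_n(K_\infty)$, the map $Z \mapsto [ZM]$ is given by multiplication by fixed matrices on each side, followed by the projection to $X_n$. It is therefore locally bi-Lipschitz. Moreover, $[Z(y)M]$ lies in $A[gM]$, which is contained in $\Omega_{1/|\Delta|}$ by Theorem \ref{th product}. Thus $\Omega_{1/|\Delta|}$ has dimension at least $2(n-1)$.

The closed orbits in $\Omega_{1/|\Delta|}$ are compact. By Item 2 in Lemma \ref{lemma orbits}, their union has dimension at most $n-1 < 2(n-1)$, and the result follows.
\end{proof}

We leave open whether the union of all bounded orbits has dimension exactly $2(n-1)$. Our last main result shows that the expected finiteness of compact orbits fails as well.

\begin{theorem} \label{th compact orbits}
The compact set $\Omega_{1/|\Delta|}$ contains infinitely many compact $A$-orbits.
\end{theorem}
\begin{proof}
Let $F = \sum_{l=0}^{n-1} F_l x^l \in L[x;\sigma]$ be non-zero, and let $(\gamma_j)_j = (F^\D(\beta_j))_j$ be its codeword. By Proposition \ref{prop no roots}, the $K$-linear map $F^\D$ is injective, so $\gamma_0, \gamma_1, \ldots, \gamma_{n-1}$ is a basis of $\F$ over $K$. We have
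$$ \D^i(\gamma_j) = \sum_{l=0}^{n-1} \sigma^i(F_l) \D^{i+l}(\beta_j). $$
Using $\D^n = w \, {\rm Id}$, this reads $(\D^i(\gamma_j))_{i,j} = g_F M$, where
$$ (g_F)_{i,i+l} = \sigma^i(F_l) \ \textrm{ if } i+l < n, \quad \textrm{and} \quad (g_F)_{i,i+l-n} = w \sigma^i(F_l) \ \textrm{ if } i+l \geq n. $$
The matrix $g_F M$ is invertible by Lemma \ref{lemma msrd}, so $g_F \in \GL_n(E_\infty)$. Up to scaling its rows, $g_F M$ equals $(\sigma^i(\gamma_j))_{i,j}$. Therefore $A[g_F M]$ is compact by Item 3 in Lemma \ref{lemma orbits}, and it lies in $\Omega_{1/|\Delta|}$ by Theorem \ref{th product}.

The embeddings $\sigma^i : L \longrightarrow E_\infty$ correspond to the $n$ places of $L$ above infinity. By weak approximation, the vectors $(\sigma^i(f))_i$, for $f \in L$, are dense in $E_\infty^n$. Each entry of $g_F$ corresponds to exactly one pair $(i,l)$, so the matrices $g_F$ are dense in $\GL_n(E_\infty)$.

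Assume that there are only finitely many distinct orbits $A[g_F M]$. Then their union is closed, and by density it contains $[gM]$ for all $g \in \GL_n(E_\infty)$. Hence all the orbits $A[gM]$ are compact, which contradicts Theorem \ref{th counterexample}.
\end{proof}

\section{Explicit descriptions and other function fields} \label{sec explicit}

In this section, we write down the field $L$ in several cases, including $n=3$ for every $q$. For these cases, Appendix \ref{app extension} is not needed. We then transfer the counterexamples to arbitrary global function fields.

\subsection{Three linear forms over any finite field} \label{subsec three forms}

Let $n=3$, so that $w = t^3$. We use Shanks' cubic polynomials \cite{shanks},
$$ f_s(X) = X^3 - sX^2 - (s+3)X - 1 = (X^3 - 3X - 1) - s(X^2+X). $$
In every characteristic, they satisfy $(X+1)^3 f_s(-1/(X+1)) = -f_s(X)$.

\begin{proposition} \label{prop shanks}
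For every $q$, there exists $s_0 \in \F_q$ such that $f_{s_0}$ is irreducible over $\F_q$. For $s = w + s_0$, the polynomial $f_s$ has a root $\theta_0 \in E_\infty$ with $|\theta_0| < 1$, and $L = E(\theta_0)$ satisfies Lemma \ref{lemma extension} with $\sigma(\theta_0) = -1/(\theta_0+1)$.
\end{proposition}
\begin{proof}
The elements $0$ and $-1$ are never roots of $f_{s_0}$. Each of the other $q-2$ elements of $\F_q$ is a root for exactly one value of $s_0$. Hence some $f_{s_0}$ has no roots in $\F_q$, and it is irreducible because it is cubic.

Now let $s = w+s_0$. The polynomial $s^{-1} f_s$ reduces to $-(X^2+X)$ modulo $1/w$, so Hensel's lemma gives $\theta_0$. The reduction of $f_s$ modulo $w$ is irreducible. Thus $[L:E] = 3$ and $w$ is inert in $L$. Finally, $L$ contains the root $-1/(\theta_0+1)$, which has absolute value $1$ and thus differs from $\theta_0$. Hence $L$ is cyclic over $E$.
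\end{proof}

\begin{example}[\textbf{A product of three linear forms}]
Take $(\beta_0,\beta_1,\beta_2) = (1, \theta_0, \theta_0^2)$, and write $\theta_i = \sigma^i(\theta_0)$ and $\ell_i = x + \theta_i y + \theta_i^2 z$. The rows of $M$ are $\ell_0$, $t\ell_1$ and $t^2\ell_2$. Theorem \ref{th product} gives
$$ \left| (\ell_0 + \lambda t \ell_1) \, \ell_1 \, \ell_2 \right| \geq 1, $$
for all non-zero $(x,y,z) \in \F_q[t]^3$ and all $\lambda \in \F_q((1/t^3))$. The roots $\theta_0, \theta_1, \theta_2$ have absolute values $q^{-3}$, $1$ and $q^3$. Hence $|\Delta| = q^6$, and all our lattices lie in $\Omega_c$ with $c = q^{-6}$. The example in Section \ref{sec intro} is the case $q=2$ and $s_0 = 0$.
\end{example}

\subsection{Kummer and Artin-Schreier extensions} \label{subsec kummer}

In both of the next examples, Hensel's lemma gives a root $\theta \in E_\infty$ of the defining equation, and the equation is irreducible modulo $w$. Therefore $L = E(\theta)$ satisfies Lemma \ref{lemma extension}. The element $(w+1)\theta$ is integral over $\F_q[w]$, so we may take $\beta_j = ((w+1)\theta)^j$.

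\begin{example}[\textbf{The case where $n$ divides $q-1$}]
Let $\omega$ generate $\F_q^*$, and let $\zeta \in \F_q^*$ have order $n$. Take
$$ \theta^n = \frac{w + \omega}{w+1} \quad \textrm{and} \quad \sigma(\theta) = \zeta\theta. $$
Then $M$ has entries $t^i \zeta^{ij} ((w+1)\theta)^j$.
\end{example}

\begin{example}[\textbf{The case $n = p$}]
Let $b \in \F_q$ have non-zero trace over $\F_p$. Take
$$ \theta^p - \theta = \frac{b}{w+1} \quad \textrm{and} \quad \sigma(\theta) = \theta + 1. $$
Then $M$ has entries $t^i ((w+1)(\theta+i))^j$.
\end{example}

\subsection{Arbitrary global function fields} \label{subsec global}

Let $K'$ be a global function field with field of constants $\F_q$, and let $v$ be any place of $K'$. Denote by $\mathcal{O}'$ the ring of functions that are regular outside $v$, and by $K'_v$ the completion at $v$.

\begin{corollary}
For every $n \geq 3$, there exist $n$ independent linear forms over $K'_v$ whose product is bounded away from zero on $(\mathcal{O}')^n \setminus \{\mathbf{0}\}$ and is not proportional to a form with coefficients in $K'$.
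\end{corollary}
\begin{proof}
Choose a non-constant $t \in \mathcal{O}'$. Its only pole is $v$. Hence $\mathcal{O}'$ is a free $\F_q[t]$-module, with a basis $\omega_1, \omega_2, \ldots, \omega_r$ that is also a basis of $K'_v$ over $K_\infty$. Extend the absolute value of $K_\infty$ to $K'_v$. By equivalence of norms, there is $\kappa > 0$ such that $|\sum_j \omega_j y_j| \geq \kappa \max_j |y_j|$, for all $y_1, y_2, \ldots, y_r \in K_\infty$.

Let $B = M(\lambda)$ be as in Theorem \ref{th counterexample}. Write a non-zero $\mathbf{x} \in (\mathcal{O}')^n$ as $\sum_j \omega_j \mathbf{x}^{(j)}$ with $\mathbf{x}^{(j)} \in \F_q[t]^n$, and choose $j$ with $\mathbf{x}^{(j)} \neq \mathbf{0}$. Then
$$ \prod_{i=0}^{n-1} |B_i(\mathbf{x})| \geq \kappa^n \prod_{i=0}^{n-1} |B_i(\mathbf{x}^{(j)})| \geq \kappa^n q^{n(n-1)/2}. $$
Finally, $K'$ is algebraic over $K$, so the argument in Theorem \ref{th counterexample} shows that the row $B_0$ is not proportional to a vector that is algebraic over $K'$.
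\end{proof}

\appendix

\section{Proof of Lemma \ref{lemma extension}} \label{app extension}

In this appendix, we construct $L$ for all $q$ and $n$. We use the following facts on cyclotomic function fields, due to Carlitz and Hayes \cite{hayes} (see also \cite[Chapter 12]{rosen}). For every non-constant $Q \in \F_q[w]$, the maximal real subfield of the $Q$-th cyclotomic function field is an abelian extension of $E = \F_q(w)$ with Galois group
$$ H_Q = (\F_q[w]/Q)^* / \F_q^*. $$
The infinite place splits completely in it. If $w$ does not divide $Q$, then the prime $w$ is unramified, and its Frobenius element is the class of $w$.

Suppose that $w \nmid Q$ and that $\chi : H_Q \longrightarrow \mathbb{Z}/m\mathbb{Z}$ is a homomorphism sending the class of $w$ to a generator. Then the fixed field of $\ker(\chi)$ is cyclic of degree $m$ over $E$, the infinite place splits completely in it, and $w$ is inert. We find such a pair $(Q,\chi)$ in two cases:
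\begin{enumerate}
\item
Let $m$ be coprime to $p$. Choose $e \geq 1$ with $q^e \equiv 1 \pmod{m(q-1)}$, and let $Q$ be the minimal polynomial over $\F_q$ of a generator of $\F_{q^e}^*$. Then $H_Q$ is cyclic and generated by $w$. Its order $(q^e-1)/(q-1)$ is a multiple of $m$, so $\chi$ exists.
\item
Let $m = p^j$ with $j \geq 1$, and take $Q = (w-1)^{p^{j-1}+1}$. Then $H_Q$ is isomorphic to the group of residues modulo $Q$ that are congruent to $1$ modulo $w-1$. The order of every element of this group divides $p^j$. The element $w$ has order exactly $p^j$, since
$$ w^{p^{j-1}} = 1 + (w-1)^{p^{j-1}} \not\equiv 1 \pmod{Q}. $$
In a finite abelian group, an element of maximal order generates a direct summand. Projecting onto this summand gives $\chi$.
\end{enumerate}

Now write $n = m p^j$ with $m$ coprime to $p$, and let $L$ be the compositum of the fields obtained for $m$ and $p^j$, omitting a factor equal to $1$. Since the degrees are coprime, $L$ is cyclic of degree $n$ and $w$ is inert in $L$. The infinite place splits completely in $L$, so $L$ embeds into $E_\infty$ over $E$. This completes the proof.

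\begin{thebibliography}{99}

\bibitem{anl}
F.~Adiceam, E.~Nesharim and F.~Lunnon.
On the $t$-adic Littlewood conjecture.
\textit{Duke Math. J.}, 170, 2021.

\bibitem{baum-sweet}
L.~E. Baum and M.~M. Sweet.
Badly approximable power series in characteristic 2.
\textit{Ann. of Math.}, 105, 1977.

\bibitem{belfiore}
J.-C. Belfiore and G.~Rekaya.
Quaternionic lattices for space-time coding.
In \textit{Proc. IEEE Information Theory Workshop}, 2003.

\bibitem{csd}
J.~W.~S. Cassels and H.~P.~F. Swinnerton-Dyer.
On the product of three homogeneous linear forms and indefinite ternary quadratic forms.
\textit{Philos. Trans. Roy. Soc. London Ser. A}, 248, 1955.

\bibitem{davenport-lewis}
H.~Davenport and D.~J. Lewis.
An analogue of a problem of Littlewood.
\textit{Michigan Math. J.}, 10, 1963.

\bibitem{ekl}
M.~Einsiedler, A.~Katok and E.~Lindenstrauss.
Invariant measures and the set of exceptions to Littlewood's conjecture.
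\textit{Ann. of Math.}, 164, 2006.

\bibitem{elmv}
M.~Einsiedler, E.~Lindenstrauss, P.~Michel and A.~Venkatesh.
Distribution of periodic torus orbits on homogeneous spaces.
\textit{Duke Math. J.}, 148, 2009.

\bibitem{elm}
M.~Einsiedler, E.~Lindenstrauss and A.~Mohammadi.
Diagonal actions in positive characteristic.
\textit{Duke Math. J.}, 169, 2020.

\bibitem{hayes}
D.~R. Hayes.
Explicit class field theory for rational function fields.
\textit{Trans. Amer. Math. Soc.}, 189, 1974.

\bibitem{hines}
R.~Hines.
Badly approximable numbers over imaginary quadratic fields.
\textit{Acta Arith.}, 190, 2019.

\bibitem{huang-shi}
Q.~Huang and R.~Shi.
Bounded diagonal orbits in homogeneous spaces over function fields.
Preprint, 2025.

\bibitem{lai-sprang}
L.~Lai and J.~Sprang.
On the $P(t)$-adic Littlewood conjecture in odd characteristics.
Preprint, 2025.

\bibitem{lam-leroy}
T.~Y. Lam and A.~Leroy.
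Vandermonde and Wronskian matrices over division rings.
\textit{J. Algebra}, 119, 1988.

\bibitem{leroy}
A.~Leroy.
Pseudo linear transformations and evaluation in Ore extensions.
\textit{Bull. Belg. Math. Soc.}, 2, 1995.

\bibitem{mahler}
K.~Mahler.
An analogue to Minkowski's geometry of numbers in a field of series.
\textit{Ann. of Math.}, 42, 1941.

\bibitem{margulis}
G.~A. Margulis.
Problems and conjectures in rigidity theory.
In \textit{Mathematics: Frontiers and Perspectives}. Amer. Math. Soc., 2000.

\bibitem{linearized}
U.~Mart\'inez-Pe\~nas.
Skew and linearized Reed-Solomon codes and maximum sum rank distance codes over any division ring.
\textit{J. Algebra}, 504, 2018.

\bibitem{ore}
O.~Ore.
Theory of non-commutative polynomials.
\textit{Ann. of Math.}, 34, 1933.

\bibitem{rosen}
M.~Rosen.
\textit{Number Theory in Function Fields}.
Graduate Texts in Mathematics 210. Springer, 2002.

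\bibitem{sethuraman}
B.~A. Sethuraman, B.~S. Rajan and V.~Shashidhar.
Full-diversity, high-rate space-time block codes from division algebras.
\textit{IEEE Trans. Inform. Theory}, 49, 2003.

\bibitem{shanks}
D.~Shanks.
The simplest cubic fields.
\textit{Math. Comp.}, 28, 1974.

\end{thebibliography}

\end{document}
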